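\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\conn}{\operatorname{conn}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hphi}{\widehat{\varphi}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\db}[1]{\llbracket #1\rrbracket}

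\title{A subquadratic time sampler for the Ising model\\ with or without external field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We sample from the ferromagnetic Ising model on any graph with $n$ vertices and $m$ edges, with arbitrary edge activities $\boldsymbol\beta>1$ and external fields $\boldsymbol\lambda\le 1-\delta$, in time $\widetilde O(m+n\min\{1/\delta,\,n^{4/5}\})$. The dependence on $1/\delta$ is linear, and $\delta=0$ is allowed. At zero field, the running time $\widetilde O(m+n^{9/5})$ improves on the $\widetilde O(m+n^2)$ bound of Feng, Guo and Zhang.

The sampler runs the Glauber dynamics of the random cluster model. Its analysis rests on three estimates that hold on every graph: a monotone Poincar\'e inequality with constant $O(1/\delta)$, an edge expansion bound for increasing events that loses only logarithms, and the H\"older continuity of the energy with exponent $1/4$.
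\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a graph with $n\ge2$ vertices and $m$ edges. Given \emph{edge activities} $\boldsymbol\beta\in(1,\infty)^E$ and \emph{external fields} $\boldsymbol\lambda\in[0,1]^V$, the \emph{ferromagnetic Ising model} is the distribution
\[
\mu(S)\propto\prod_{e\in m(S)}\beta_e\prod_{v\in S}\lambda_v,\qquad S\subseteq V,
\]
where $m(S)$ consists of the edges with both or neither of their endpoints in $S$. The case $\boldsymbol\lambda=\one$ is called \emph{zero field}. We study how fast one can sample from $\mu$.

Jerrum and Sinclair~\cite{JS93} showed that this model is tractable on all graphs and at all temperatures. Guo and Jerrum~\cite{GJ18} and Feng, Guo and Wang~\cite{FGW23} carried their canonical paths over to the Glauber dynamics of the random cluster model. On general graphs these bounds are polynomials of degree at least three.

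Faster samplers are known in two separate regimes. When $\boldsymbol\lambda\le1-\delta$ for a constant $\delta>0$, Chen and Zhang~\cite{CZ23} used the field dynamics to reach time $m(\log n)^{O(\delta^{-2})}$. Feng and Yang~\cite{FY25} made the exponent of the logarithm absolute, with a prefactor that depends on $\delta$ and $\boldsymbol\beta$. At zero field, Feng, Guo and Zhang~\cite{FGZ26} recently reached time $\widetilde O(m+n^2)$ for a constant uniform activity $\beta$. Near-linear time is known at zero field up to the tree uniqueness threshold~\cite{Mia26}, but to our knowledge no subquadratic bound was known for all graphs and temperatures. This leaves two questions.

\begin{center}
\emph{Can the dependence on $1/\delta$ be made polynomial?\\ Can the quadratic bound be beaten when $\delta=0$?}
\end{center}

The answer to both is yes.

\begin{theorem}\label{thm:main}
There is an algorithm that, given a graph $G$, parameters $\boldsymbol\beta\in(1,\infty)^E$ and $\boldsymbol\lambda\in[0,1-\delta]^V$ with $\delta\in[0,1)$, and $\eps\in(0,1/2)$, outputs a sample within total variation distance $\eps$ of $\mu$ in time
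\[
O\Big(\big(m+n\min\{\delta^{-1},\,n^{4/5}\}\big)\log^{9}(n/\eps)\Big).
\]
The implied constant is absolute.
\end{theorem}

\begin{remark}
Operations on real numbers have unit cost. Replacing $S$ by $V\setminus S$ inverts the fields, so the theorem also covers $\boldsymbol\lambda\ge1$. By the Edwards--Sokal coupling, the random cluster model can be sampled within the same time.
\end{remark}

Table~\ref{tab} places Theorem~\ref{thm:main} among the earlier bounds for general graphs.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}
\hline
reference & running time & range\\ \hline
\cite{CZ23} & $m(\log n)^{O(\delta^{-2})}$ & constant $\delta>0$, $\ \boldsymbol\beta\ge1+\Omega(1)$\\ \hline
\cite{FY25} & $C(\boldsymbol\beta,\delta)\cdot\widetilde O(m)$ & constant $\delta>0$, $\ \boldsymbol\beta\ge1+\Omega(1)$\\ \hline
\cite{FGZ26} & $\widetilde O(m)+\widetilde O_\beta(n^2)$ & $\boldsymbol\lambda=\one$, constant uniform $\beta$\\ \hline
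Theorem~\ref{thm:main} & $\widetilde O(m+n\min\{\delta^{-1},n^{4/5}\})$ & all $\delta\ge0$, all $\boldsymbol\beta>1$\\ \hline
\end{tabular}
\caption{Samplers for the ferromagnetic Ising model with $\boldsymbol\lambda\le1-\delta$}\label{tab}
\end{table}

Following~\cite{FGZ26}, we contract highly connected parts of the graph and then run the Glauber dynamics of the random cluster model (see Section~\ref{sec:prelim} for definitions). Theorem~\ref{thm:main} is derived in Appendix~\ref{app} from the following mixing bounds.

\begin{theorem}\label{thm:mix}
Consider the random cluster model on a loopless multigraph with $m\ge1$ edges, activities $1<\beta_e\le B$ and fields $\boldsymbol\lambda\in[0,1]^V$. Let $N=n+\sum_e\log\beta_e$ and $\eps\in(0,1/2)$. The Glauber dynamics satisfies the following.
\begin{enumerate}
\item If $\boldsymbol\lambda\le1-\delta$ with $\delta>0$, then $\Tmix(\eps)=O\big((1+\log B)\,\delta^{-1}\,m\log(m/\eps)\big)$.
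\item For all $\boldsymbol\lambda$, the mixing time from the all-open state is
\[
\Tmix(\eps,E)=O_B\big(m\,N^{4/5}\log^{5/2}N\,\log^2(m/\eps)\big).
\]
\end{enumerate}
\end{theorem}

For constant parameters, part (1) has the optimal order $m\log m$, which is already needed when $G$ is a matching. This order was known for bounded degree~\cite{FGW23}. For unbounded degree, \cite{FY25} obtained $m\,\mathrm{polylog}(n)$ from the all-open state. Part (2) should be compared with the worst-start bound $O(nm\log(m/\eps))$ of~\cite{FGZ26}.

The proof tracks the expected number of open edges in excess of its stationary value. The idea of doing so through a \emph{monotone edge-count Poincar\'e inequality} is due to~\cite{FGZ26}, where such an inequality is proved at zero field with constant $O(n)$. We add three ingredients. The first is a version with constant $O(1/\delta)$, regardless of the degrees (Lemma~\ref{lem:field}). The second is an edge expansion bound (Lemma~\ref{lem:exp}): until the chain is close to stationarity, the excess drops by $1/\mathrm{polylog}(N)$ every $m$ steps. The third says that an extra field of strength $s$ adds only $O(Ns^{1/4})$ open edges (Section~\ref{sec:conc}). Thus, by comparison with the model that has the extra field, the excess falls to $\widetilde O(Ns^{1/4})$ within $\widetilde O(1/s)$ sweeps, and expansion removes the rest in $\widetilde O(Ns^{1/4})$ more sweeps. The two terms balance at $s=N^{-4/5}$.

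The third ingredient is a quantitative statement that the energy of an Ising ferromagnet has no jumps. Continuity results of this kind were proved on transitive graphs by Raoufi~\cite{Rao20} in the amenable case and, with a graph-dependent H\"older exponent, by Hutchcroft~\cite{Hut20} in the unimodular nonamenable case. Our estimate needs no symmetry.

\subsection{Open problems}
\begin{itemize}
\item We do not obtain near-linear time at zero field, and we have no reason to think that $9/5$ is optimal. The Glauber dynamics is conjectured not to mix in near-linear time on all graphs~\cite{FGZ26}, so a different algorithm may be required.
\item Theorem~\ref{thm:mix}(2) is proved only from the all-open state. Does it hold from every state?
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Put $J_e=\frac12\log\beta_e$, $h_v=\frac12\log(1/\lambda_v)$, $p_e=1-e^{-2J_e}$ and $t_e=\tanh J_e$. For a set of edges $F$, write $J(F)=\sum_{e\in F}J_e$ and $t^F=\prod_{e\in F}t_e$. Let $\bar J=\frac12\log B$ and $d(v)=1+\sum_{e\in E:\,e\ni v}J_e$, so that $N=\sum_v d(v)$. In the proofs we assume $h_v<\infty$. The lemmas of Section~\ref{sec:outline} extend to $\lambda_v=0$ by continuity.

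The graph $G^*=(V^*,E^*)$ is obtained by adding a \emph{ghost} vertex $\gh$ and joining it to each $v\in V$ with coupling $h_v$. Giving spin $-1$ to the vertices of $S$ and $+1$ to the others turns $\mu$ into the distribution proportional to $\exp(\sum_{e\in E^*}J_e\sigma_e)$ with $\sigma_\gh=+1$, where $\sigma_{uv}=\sigma_u\sigma_v$. We write $\av{\cdot}$ for its expectation and $\av{\cdot\,;\cdot}$ for its covariance. Correlations of an even number of spins are unchanged if $\sigma_\gh$ is left free, so $G^*$ can be treated as a zero-field model.

We use Griffiths' inequalities: correlations are nonnegative and increase with the couplings. We also use the GHS inequality~\cite{GHS70}: for nonnegative fields $\boldsymbol h$, the function $r\mapsto\av{\sigma_a}_{r\boldsymbol h}$ is concave on $[0,\infty)$. It gives
\begin{equation}\label{eq:ghs}
\sum_{x\in V}h_x\av{\sigma_a;\sigma_x}\le\av{\sigma_a}\le1 .
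\end{equation}
Integrating it gives Newman's bound~\cite{New75}: at zero field and for $a_i\ge0$,
\begin{equation}\label{eq:gauss}
\big\langle e^{\sum_ia_i\sigma_i}\big\rangle\le\exp\Big(\tfrac12\sum_{i,j}a_ia_j\av{\sigma_i\sigma_j}\Big).
\end{equation}

\subsection{Random cluster model and Glauber dynamics}
The \emph{random cluster model} is the distribution
\[
\varphi(X)\propto\prod_{e\in X}p_e\prod_{e\notin X}(1-p_e)\prod_{C}\Big(1+\prod_{v\in C}\lambda_v\Big),\qquad X\subseteq E,
\]
where $C$ ranges over the components of $(V,X)$. The Edwards--Sokal coupling (see~\cite[Proposition 2.3]{FGW23}) links it to $\mu$. Putting each component $C$ into $S$ independently with odds $\prod_{v\in C}\lambda_v$ produces $S\sim\mu$. Conversely, given $S\sim\mu$, opening each $e\in m(S)$ independently with probability $p_e$ produces $X\sim\varphi$.

A step of the \emph{Glauber dynamics} $P$ picks a uniform edge $e=uv$ and declares it open with probability
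\begin{equation}\label{eq:ce}
c_e(X)=\frac{p_er}{p_er+1-p_e}\in[t_e,p_e].
\end{equation}
Here $r=1$ if $u$ and $v$ are connected in $X\setminus\{e\}$. Otherwise $r=\frac12(1+\tanh h(C_u)\tanh h(C_v))$, where $h(C_u)$ and $h(C_v)$ are the sums of the $h_x$ over their components in $X\setminus\{e\}$. Let $\Tmix(\eps,X_0)$ be the least $k$ with $\TV(P^k(X_0,\cdot),\varphi)\le\eps$, and let $\Tmix(\eps)$ be its maximum over $X_0$.

The probability $c_e(X)$ increases with $X$ and with $\boldsymbol h$. Using the same edge and the same uniform random number therefore couples all the chains monotonically in the initial state and in $\boldsymbol h$. In particular, $P$ preserves increasing functions. For an increasing $f:2^E\to\mathbb R$ define
\[
\nabla_ef(X)=f(X\cup\{e\})-f(X),\qquad I(f)=\sum_{e\in E}J_e\,\varphi[\nabla_ef].
\]

\subsection{Random currents and their relation to the random cluster model}
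The facts below are standard; see~\cite{Aiz82,DC16}. They hold on any finite multigraph $\sG$ with couplings $J$ and zero field, loops allowed. We apply them to $G^*$, its subgraphs and its contractions. Write $\tau_\sG(u,v)=\av{\sigma_u\sigma_v}_\sG$, with the value $0$ if $u$ or $v$ is not a vertex of $\sG$. We denote deletion of vertices by $\sG\setminus A$ and deletion of edges by $\sG-F$.

Let $\bn_1,\bn_2,\xi$ be independent random multigraphs, each containing an independent $\mathrm{Poisson}(J_e)$ number of labelled \emph{copies} of every edge $e$. Let $\partial$ denote the set of odd-degree vertices, called \emph{sources}, and abbreviate $\{u\}\triangle\{v\}$ to $uv$. For a function $F$ of $(\bn_1,\bn_2,\xi)$ put
\[
\db{F}^{A,A'}=\frac{\E\big[F\,\one(\partial\bn_1=A,\ \partial\bn_2=A')\big]}{\E[\one(\partial\bn_1=\partial\bn_2=\varnothing)]}.
\]
From now on, when currents are involved, $\P$ and $\E$ refer to the probability measure $\db{\cdot}^{\varnothing,\varnothing}$. Let $H=\bn_1+\bn_2$, let $K(v)$ be the vertex set of the cluster of $v$ in $H$, and write $u\lr v$ for $u\in K(v)$.

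\begin{enumerate}
\item[(C1)] We have $\db{1}^{A,A'}=\av{\sigma_A}\av{\sigma_{A'}}$, where $\sigma_A=\prod_{v\in A}\sigma_v$. Under $\db{\cdot}^{A,\varnothing}$, the set $\eta$ of edges with an odd number of copies in $\bn_1$ has weight $t^\eta\one(\partial\eta=A)/Z(\sG)$, where $Z(\sG)=\sum_{\partial\eta=\varnothing}t^\eta$.
\item[(C2)] \emph{Switching.} Given $H$, the current $\bn_1$ is uniform among the sub-multigraphs of $H$ with the prescribed sources. If $u\lr v$, symmetric difference with a $u$--$v$ path is a bijection between those with sources $A$ and those with sources $A\triangle uv$. Hence $\db{F\one(u\lr v)}^{A,A'}=\db{F\one(u\lr v)}^{A\triangle uv,A'\triangle uv}$ for functions $F$ of $H$. In particular $\P(u\lr v)=\tau(u,v)^2$.
\item[(C3)] \emph{Markov property.} Given the union $A$ of the clusters of some fixed vertices and the currents on $A$, the currents on $\sG\setminus A$ are independent currents on that graph with the remaining sources.
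\item[(C4)] \emph{Lifting}~\cite{LW16}. Let $\hphi$ be the law of a $\mathrm{Poisson}(2J)$ multigraph $\bw$ reweighted by $2^{\#\text{components}}$, and let $C(v)$ be the component of $v$ in $\bw$. Then $\db{F(\bn_1+\xi)}^{uv,\varnothing}=\hphi[F\,\one(u\in C(v))]$. Indeed, before conditioning on sources, $\bn_1$ is a uniform sub-multigraph of $\bn_1+\xi$. For $\sG=G^*$, the set $X$ of edges of $E$ present in $\bw$ has law $\varphi$. The measure $\hphi$ satisfies the FKG lattice condition.
\item[(C5)] \emph{Mecke's formula.} For $Y\sim\mathrm{Poisson}(J)$, the mean of $YF(Y)$ is $J$ times the mean of $F(Y+1)$. In particular, for $e=uv$,
$\hphi[\bw(e)F(\bw)]=J_e\,\hphi[(1+\one(u\in C(v)))F(\bw+e)]$.
\end{enumerate}
A function $f$ of $X$ is regarded as a function of $\bw$. Then $\nabla_ef=0$ for every ghost edge $e$.

\section{Proof outline}\label{sec:outline}

In this section we state the three estimates and deduce Theorem~\ref{thm:mix} from them.

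\begin{lemma}\label{lem:field}
If $h_v\ge h$ for all $v\in V$, where $0<h\le1$, then every increasing $f$ satisfies
$\Cov_\varphi(f,|X|)\le 66\,I(f)/h$.
\end{lemma}

\begin{lemma}\label{lem:exp}
There is $c=c(B)>0$ such that, for all fields, every increasing $f$ satisfies
\[
I(f)\ge \frac{c}{\log^{5/2}N}\ \varphi\big[\,|f-\varphi[f]|\,\big].
\]
\end{lemma}

\begin{lemma}\label{lem:conc}
Let $s=N^{-4/5}$, and let $\varphi_s$ be the random cluster model with fields $h_v+s\,d(v)$. Under both $\varphi$ and $\varphi_s$, the probability that $|X|$ differs from $\varphi[|X|]$ by at least $D$ is at most $2e^{70-sD}$.
\end{lemma}

They are proved in Sections~\ref{sec:field}, \ref{sec:exp} and~\ref{sec:conc}, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Let $X_k$ be the chain started from $E$, let $g_k$ be the density of its law with respect to $\varphi$, and put
\[
\Delta_k=\E|X_k|-\varphi[|X|]=\Cov_\varphi(g_k,|X|).
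\]
By reversibility $g_k=P^kg_0$, so $g_k$ is increasing. The monotone coupling with a stationary chain shows that $\TV(X_k,\varphi)\le\Delta_k$. Since $c_e\ge t_e\ge J_e/(1+\bar J)$, reversibility also gives
\begin{equation}\label{eq:drift}
\Delta_k-\Delta_{k+1}=\frac1m\sum_{e\in E}\varphi[c_e\nabla_eg_k]\ge\frac{I(g_k)}{(1+\bar J)m}.
\end{equation}

(1) We argue as in~\cite{FGZ26}. If $h_v\ge h$ for all $v$, then Lemma~\ref{lem:field} and~\eqref{eq:drift} show that $\Delta_k$ contracts by the factor $1-h/(66(1+\bar J)m)$ in each step. The chain started from $\varnothing$ has a decreasing density, so its deficit of edges contracts by the same factor. Every other chain, including a stationary one, is sandwiched between these two. Hence
\begin{equation}\label{eq:mixh}
\max_{X_0}\TV(P^k(X_0,\cdot),\varphi)\le m\exp\Big(-\frac{hk}{66(1+\bar J)m}\Big).
\end{equation}
It remains to take $h=\delta/2$.

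(2) Let $s=N^{-4/5}$, $\zeta=\eps/(6m)$ and $D=(70+\log(2/\zeta))/s$. Let $X'_k\supseteq X_k$ be the monotonically coupled chain for $\varphi_s$, also started from $E$. All fields of $\varphi_s$ are at least $s$. By~\eqref{eq:mixh}, there is $k_0=O_B(ms^{-1}\log(m/\eps))$ such that $\TV(X'_k,\varphi_s)\le\zeta$ for $k\ge k_0$.

Write $U(X)=|X|-\varphi[|X|]$. For $k\ge k_0$, Lemma~\ref{lem:conc} shows that $U(X_k)>D$ has probability at most $2\zeta$, and that $\varphi(U<-D)\le\zeta$. Truncating $U$ to $[-D,D]$ yields
\[
\Delta_k\le2D\cdot\TV(X_k,\varphi)+3m\zeta=D\,\varphi[|g_k-1|]+\eps/2 .
\]
Combining this with Lemma~\ref{lem:exp} and~\eqref{eq:drift}, we get
\[
\Delta_{k+1}-\frac\eps2\le\Big(1-\frac{c}{(1+\bar J)\,mD\log^{5/2}N}\Big)\Big(\Delta_k-\frac\eps2\Big),\qquad k\ge k_0 .
\]
As $\Delta_{k_0}\le m$, a further $O_B(mD\log^{5/2}N\log(m/\eps))$ steps bring $\Delta_k$ down to $\eps$.
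\end{proof}

\section{Edge-count inequality under an external field}\label{sec:field}

In this section we prove Lemma~\ref{lem:field}.

\subsection{Flipping trails from a root}
Let $\sG$ be any zero-field multigraph, and let $f$ be an increasing function of the set of edges present in $\bw$. We flip the edges of a closed trail one at a time, as in~\cite{JS93,GJ18,FGZ26}, and record the vertex at which the trail starts.

Fix $H$ and $\xi$, a vertex $r$, and a copy $\alpha\in H$ with an endpoint $x\in K(r)$. Let $c_r(\alpha)$ be the average of
\[
|f((Y\triangle\alpha)+\xi)-f(Y+\xi)|
\]
over all $Y\subseteq H$ with $\partial Y=rx$. The bijection $Y\mapsto Y\triangle\alpha$ shows that the choice of endpoint does not matter. Let $\cost(r)$ be the sum of $c_r(\alpha)$ over all copies in the cluster of $r$.

Suppose that $Y$ is a uniform sourceless sub-multigraph of $H$ and that $\gamma$ is a closed trail in $H$ starting at $r$. After flipping a prefix of $\gamma$ that ends at $x$, the result is uniform among the sub-multigraphs with sources $rx$. Therefore
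\begin{equation}\label{eq:trail}
\E_Y|f(Y+\xi)-f((Y\triangle\gamma)+\xi)|\le\sum_{\alpha\in\gamma}c_r(\alpha).
\end{equation}

\begin{lemma}\label{lem:root}
For every vertex $r$,
\begin{equation}\label{eq:cost}
\E\cost(r)=\sum_{e=xy}J_e\,\hphi\Big[\nabla_ef\cdot\big(\one(r\in C(x))\,\tau(r,y)+\one(r\in C(y))\,\tau(r,x)\big)\Big].
\end{equation}
Moreover, if $E_r$ is the set of edges incident to $r$, then
\begin{equation}\label{eq:root}
\Cov_{\hphi}(f,\bw(E_r))\le\sum_{e\in E_r}J_e\hphi[\nabla_ef]+\sum_{e=xy}J_e\,\hphi\big[\nabla_ef\cdot(\one(r\in C(x))+\one(r\in C(y)))\big].
\end{equation}
\end{lemma}

\begin{proof}
By (C2), the copies of $e=xy$ contribute
\[
\db{\bn_2(e)\,\nabla_ef(\bn_1+\xi)+\bn_1(e)\,\nabla_ef(\bn_1-e+\xi)}^{rx,rx}
\]
to $\E\cost(r)$. By (C5) this equals $J_e\db{\nabla_ef(\bn_1+\xi)}^{rx,ry}+J_e\db{\nabla_ef(\bn_1+\xi)}^{ry,rx}$. Now (C1) and (C4) give~\eqref{eq:cost}.

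For~\eqref{eq:root}, write $\bw=\bn_1+\xi$. By (C5), $\Cov(f,\xi(e))=J_e\hphi[\nabla_ef]$, which accounts for the first sum. Since $\bn_2$ is an independent copy of $\bn_1$,
\[
\Cov(f,\bn_1(E_r))=\E\big[f(\bn_1+\xi)\,(\bn_1(E_r)-\bn_2(E_r))\big]=\E\sum_{\alpha}f(\bn_1+\xi)\,\epsilon_\alpha .
\]
Here $\alpha$ ranges over the copies in $H$ incident to $r$, and $\epsilon_\alpha=1$ or $-1$ according as $\alpha\in\bn_1$ or not.

Condition on $H$ and $\xi$. All degrees of $H$ are even, so the cluster of $r$ has an Euler tour. Cut the tour at its visits to $r$. This gives edge-disjoint closed trails, each containing at most two copies incident to $r$. If $\alpha$ lies on the trail $\gamma$, the involution $\bn_1\mapsto\bn_1\triangle\gamma$ preserves the conditional law and negates $\epsilon_\alpha$. So the conditional mean of $f\epsilon_\alpha$ is at most half the left side of~\eqref{eq:trail}. Summing over $\alpha$ gives $\Cov(f,\bn_1(E_r))\le\E\cost(r)$. Finally, use~\eqref{eq:cost} and $\tau\le1$.
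\end{proof}

\subsection{Influence of one spin on the energy}
The GHS inequality bounds the influence of a spin on the energy by its influence on the magnetization times the maximum degree; see~\cite{ABF87}. We need a version with no degree factor. The proof uses the duplicated spins of~\cite{Leb74}.

\begin{lemma}\label{lem:abf}
For all nonnegative couplings and fields and every $z\in V$,
\[
\sum_{e\in E^*}J_e\av{\sigma_z;\sigma_e}\le5\sum_{u\in V}\av{\sigma_z;\sigma_u}+8 .
\]
\end{lemma}

\begin{proof}
Take independent samples $\sigma,\sigma'$ and let $\mathcal D=\{v:\sigma_v\ne\sigma'_v\}$. Open each edge that has both endpoints in $\mathcal D$ and $\sigma_e=1$ independently with probability $1-e^{-4J_e}$. Let $C$ be the open cluster of $z$, let $\partial_EC$ be the set of edges of $E^*$ with exactly one endpoint in $C$, and let $\mathcal Y=\{\sigma_z=1,\sigma'_z=-1\}$.

An edge inside $\mathcal D$ has weight $e^{2J_e\sigma_e}$, and an edge leaving $\mathcal D$ has weight $1$. So, as in the Edwards--Sokal coupling, exchanging $\sigma$ and $\sigma'$ on one open cluster in $\mathcal D$ preserves the joint law. Together with the identity $\av{\sigma_z;F}=2\E[\one_{\mathcal Y}(F(\sigma)-F(\sigma'))]$, this gives
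\begin{equation}\label{eq:dup}
\av{\sigma_z;\sigma_u}=4\P(\mathcal Y,\ u\in C),\qquad\av{\sigma_z;\sigma_e}\le4\P(\mathcal Y,\ e\in\partial_EC).
\end{equation}

Fix $A\subseteq V$ containing $z$. Let $E[A]$ be the set of edges inside $A$, and let $\conn_\theta(A)$ be the probability that a $\mathrm{Poisson}(\theta J)$ multigraph on $G[A]$ is connected. On the event $\mathcal Y\cap\{C=A\}$, an edge $e\in\partial_EA$ with outer endpoint $v(e)$ has weight $e^{-2J_e}$ if $v(e)\in\mathcal D$, and weight $1$ otherwise. Let $\mathcal Z$ and $\mathcal Z_A$ be the spin partition functions of $G^*$ and $G^*\setminus A$, and let $\av{\cdot}_A$ refer to $G^*\setminus A$. Then
\[
\P(\mathcal Y,C=A)=\conn_4(A)\,e^{2J(E[A])-J(\partial_EA)}\,\frac{\mathcal Z_A^2}{\mathcal Z^2}\,\Big\langle e^{\sum_{e\in\partial_EA}J_e\sigma_{v(e)}\sigma'_{v(e)}}\Big\rangle_A^{\otimes2}.
\]
Put $Q=\av{\exp\sum_{e\in\partial_EA}J_e\sigma_{v(e)}}_A$. Expand the exponentials in power series. All correlations lie in $[0,1]$, so $Q\ge1$ and the last factor above is at most $Q$. Keeping only the configurations with $\sigma=1$ on $A$ shows that $\mathcal Z\ge e^{J(E[A])}\mathcal Z_AQ$. Hence
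\[
\P(\mathcal Y,C=A)\le\conn_4(A)\,e^{-J(\partial_EA)} .
\]
If each copy is retained with probability $1/8$, a given spanning tree survives with probability $8^{1-|A|}$. So $\conn_4(A)\le8^{|A|}\conn_{1/2}(A)$. Also, $\conn_{1/2}(A)e^{-J(\partial_EA)/2}$ is the probability that $A$ is the cluster of $z$ in a $\mathrm{Poisson}(J/2)$ multigraph. Summing over $A$,
\[
\E\big[\one_{\mathcal Y}\exp\big(J(\partial_EC)/2-|C|\log8\big)\big]\le1 .
\]
Since $x\le e^x$, we obtain $\E[\one_{\mathcal Y}J(\partial_EC)]\le2+2\log8\cdot\E[\one_{\mathcal Y}|C|]$. The lemma follows from~\eqref{eq:dup} and $2\log8<5$.
\end{proof}

\subsection{Exploring the cluster of the ghost (proof of Lemma~\ref{lem:field})}
Let $\bw\sim\hphi$ on $G^*$, let $|\bw|$ be its total number of copies, and let $W=C(\gh)$. As $|\bw|-|X|$ is increasing, FKG gives $\Cov(f,|X|)\le\Cov(f,|\bw|)$. By (C5) and~\eqref{eq:root} with $r=\gh$,
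\[
\sum_{v\in V}h_v\Cov(f,\one(v\in W))=\Cov(f,\bw(E_\gh))\le2I(f).
\]
Each term on the left is nonnegative, so
\begin{equation}\label{eq:W}
\Cov(f,|W|)\le2I(f)/h .
\end{equation}

Let $W_j$ be the ball of radius $j$ around $\gh$ in $\bw$, with $W_{-1}=\varnothing$. Let $L_j$ be the set of edges that meet $W_j$ but not $W_{j-1}$. Let $\cF_j$ be generated by $\bw$ on $L_0\cup\dots\cup L_{j-1}$; it determines $W_j$. Given $\cF_j$, the unrevealed edges follow $\hphi$ on the graph obtained by deleting $W_{j-1}$ and contracting $W_j\setminus W_{j-1}$ to a single vertex. The filtration stabilizes at some $\cF_\infty$, and
\begin{equation}\label{eq:mart}
\Cov(f,|\bw|)=\sum_{j\ge0}\E\Cov\big(f,\E[|\bw|\mid\cF_{j+1}]\ \big|\ \cF_j\big)+\E\Cov(f,|\bw|\mid\cF_\infty).
\end{equation}

Condition on $\cF_j$. For $A\subseteq V\setminus W_j$, let $\av{\cdot}^{A}$ be the Ising model on $G[V\setminus W_j]$ with the spins of $A$ fixed to $+1$ and no other field. Define
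\[
\Psi(A)=\sum_{e\subseteq V\setminus W_j}J_e(1+\av{\sigma_e}^A),\qquad\Theta(A)=\sum_{u\in V\setminus W_j}\av{\sigma_u}^A .
\]
With $A_j=W_{j+1}\setminus W_j$, and up to $\cF_j$-measurable terms, we have
\[
\E[|\bw|\mid\cF_{j+1}]=\bw(L_j)+\Psi(A_j),\qquad\E[|W|\mid\cF_{j+1}]=\Theta(A_j).
\]
For $z\notin A$ we have $\av{F}^{A\cup\{z\}}-\av{F}^A=\av{\sigma_z;F}^A/(1+\av{\sigma_z}^A)$. So Lemma~\ref{lem:abf}, with $A$ contracted to the ghost, gives
\[
\Psi(A\cup\{z\})-\Psi(A)\le5\big(\Theta(A\cup\{z\})-\Theta(A)\big)+8 .
\]
Adding one copy of an edge of $L_j$ adds at most one vertex to $A_j$. Therefore $5\Theta(A_j)+8\bw(L_j)-\Psi(A_j)$ is an increasing function of $\bw|_{L_j}$, and by FKG its conditional covariance with $f$ is nonnegative. Insert this in~\eqref{eq:mart}. The terms involving $\Theta$ add up to $\Cov(f,|W|)$, so
\begin{equation}\label{eq:three}
\Cov(f,|\bw|)\le5\Cov(f,|W|)+9\sum_j\E\Cov(f,\bw(L_j)\mid\cF_j)+\E\Cov(f,|\bw|\mid\cF_\infty).
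\end{equation}

For the middle sum, apply~\eqref{eq:root} to the contracted vertex. Let $\ell(x)$ be the distance from $x$ to $\gh$ in $\bw$, and put $\kappa(x)=\ell(x)+1$ for $x\in W$ and $\kappa(x)=0$ otherwise. An edge belongs to at most one $L_j$, and an edge at $x\in W$ is unrevealed at time $j$ only if $j\le\ell(x)$. Hence
\[
\sum_j\E\Cov(f,\bw(L_j)\mid\cF_j)\le\sum_{e=xy\in E}J_e\,\hphi\big[\nabla_ef\cdot(1+\kappa(x)+\kappa(y))\big].
\]
For the last term of~\eqref{eq:three}, the unrevealed edges follow $\hphi$ on the loopless graph $G[V\setminus W]$. Sum~\eqref{eq:root} over all its vertices $r$ and divide by two. With $\kappa'(x)=|C(x)|\one(x\notin W)$, this gives
\[
\E\Cov(f,|\bw|\mid\cF_\infty)\le\sum_{e=xy\in E}J_e\,\hphi\big[\nabla_ef\cdot\big(1+\tfrac12\kappa'(x)+\tfrac12\kappa'(y)\big)\big].
\]

Now $\nabla_ef$ depends only on $X$, so we may average $\kappa$ and $\kappa'$ given $X$. On the component $C$ of $x$ in $X$, the ghost edges are independent $\mathrm{Poisson}(2h_v)$ variables, reweighted by a factor $2$ when all of them vanish. Thus
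\[
\E[\kappa'(x)\mid X]\le2|C|e^{-2h|C|}\le\frac1{eh}.
\]
If $k<\ell(x)<\infty$, then at least $k$ vertices lie within distance $k-1$ of $x$ in $X$, none of them has a ghost edge, and some other vertex of $C$ has one. This has conditional probability at most $e^{-2hk}$. So $\E[\kappa(x)\mid X]\le2+1/(2h)$. Substituting these bounds and~\eqref{eq:W} in~\eqref{eq:three} gives
\[
\Cov(f,|\bw|)\le\Big(\frac{10}h+45+\frac9h+1+\frac1{eh}\Big)I(f)\le\frac{66}h\,I(f). \tag*{\qed}
\]

\section{Edge expansion of the random cluster model}\label{sec:exp}

In this section we prove Lemma~\ref{lem:exp}. We first prove it up to an additive error, and then remove the error by induction. Throughout the section $G$ may have loops, and $N\ge2$ is any upper bound on $n+2J(E)$.

\subsection{Expansion with an additive error}
We need a lower bound on a three-point connection probability. It is a form of the monotonicity in the sources from~\cite[Appendix A]{AD21}.

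\begin{lemma}\label{lem:tri}
On any zero-field multigraph $\sG$, we have $\P(y\lr i,\ y\lr j)\ge\tau(y,i)\,\tau(i,j)\,\tau(j,y)$.
\end{lemma}

\begin{proof}
Let $\tau'=\tau_{\sG\setminus K(j)}(y,i)$, so that $\tau'\le\tau(y,i)$ by Griffiths' inequality. By (C3) and (C2),
\[
\E\tau'=\db{y\nlr j}^{yi,\varnothing}=\tau(y,i)-\tau(y,j)\tau(j,i),\qquad\P(y\lr i,\ y\nlr j)=\E\tau'^2\le\tau(y,i)\,\E\tau' .
\]
Subtract the last bound from $\P(y\lr i)=\tau(y,i)^2$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $f:2^E\to[0,1]$ be increasing, let $\zeta\in(0,1/2)$, and let $X,X'\sim\varphi$ be independent. Then
$\E|f(X)-f(X')|\le O(\log^{5/2}(N/\zeta))\,I(f)+\zeta$.
\end{lemma}

\begin{proof}
Work on $G^*$, which has $\nu=n+1$ vertices. Let $L=C_0\log(N/\zeta)$ for a large absolute constant $C_0$. Represent $X$ and $X'$ by $\bn_1+\xi$ and $\bn_2+\xi'$, where $\xi'$ is an independent copy of $\xi$.

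Resampling $\xi(e)$ changes $f(\bn_2+\xi)$ by at most $2J_e\varphi[\nabla_ef]$ in mean absolute value. Doing so edge by edge gives $\E|f(\bn_2+\xi)-f(\bn_2+\xi')|\le2I(f)$.

To pass from $\bn_1$ to $\bn_2=\bn_1\triangle H$, flip the clusters of $H$ one after another, each along an Euler tour from a uniformly chosen root. Between two tours, the current is again uniform and sourceless given $H$. So~\eqref{eq:trail} gives
\[
\E|f(\bn_1+\xi)-f(\bn_2+\xi)|\le\E\sum_{i\in V^*}\frac{\cost(i)}{|K(i)|}.
\]
Let $\mathcal Q=\{2^{-j}:1\le j\le1+\log_2\nu\}$. For $1\le k\le\nu$, the term with $2^{j-1}\le k<2^j$ shows that $1/k\le8\sum_{q\in\mathcal Q}q(1-q)^k$. Mark each vertex independently with probability $q$, and let $S_q$ be the union of the clusters of $H$ with no marked vertex. Then
\begin{equation}\label{eq:dyadic}
\E|f(\bn_1+\xi)-f(\bn_2+\xi)|\le8\sum_{q\in\mathcal Q}q\ \E\sum_{i\in S_q}\cost(i).
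\end{equation}

Fix $q$. Condition on the marks, on $S=S_q$, and on $(\bn_1,\bn_2,\xi)$ outside $G^*[S]$. By (C3), what remains is a fresh triple on $G^*[S]$; we use the subscript $S$ for this graph. For $y\in S$, let
\[
M_y=\max_C\sum_{i\in C}\tau_S(i,y),
\]
where $C$ ranges over the components of the restriction of $\bw=\bn_1+\xi$ to $G^*[S]$. Apply~\eqref{eq:cost} on $G^*[S]$, sum over the root, and average over the conditioning. This yields
\begin{equation}\label{eq:M}
\E\sum_{i\in S}\cost(i)\le2\sum_{e\in E}J_e\,\E\big[\nabla_ef(\bw)\cdot\max_{y\in S}M_y\big],
\end{equation}
where an empty maximum is $0$.

It remains to bound $M_y$ with high probability. Some cluster of $H$ with at least $L/q$ vertices is unmarked with probability at most $\nu e^{-L}$. Call $S$ \emph{good} if, under $\P_S$, a cluster with at least $L/q$ vertices exists with probability at most $\nu^{-2}$. By Markov's inequality, $S$ fails to be good with probability at most $\nu^3e^{-L}$. For good $S$, Lemma~\ref{lem:tri} gives
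\[
\sum_{i,j\in S}\tau_S(y,i)\,\tau_S(i,j)\,\tau_S(j,y)\le\E_S|K(y)|^2\le2L^2/q^2 .
\]
Put $a_i=\tau_S(i,y)$. By the Edwards--Sokal coupling and~\eqref{eq:gauss}, for every $\theta>0$,
\[
\tfrac12\hphi_S[e^{\theta M_y}]\le\hphi_S\Big[\prod_C\cosh\Big(\theta\sum_{i\in C}a_i\Big)\Big]=\big\langle e^{\theta\sum_ia_i\sigma_i}\big\rangle_S\le e^{\theta^2L^2/q^2}.
\]
Taking $\theta=q/\sqrt L$ gives $\hphi_S(M_y\ge2L^{3/2}/q)\le2e^{-L}$.

Thus $\max_yM_y\le2L^{3/2}/q$ outside an event of probability $(\nu^3+2\nu)e^{-L}$. On that event we use $M_y\le\nu$ and $\nabla_ef\le1$. By~\eqref{eq:M}, the right side of~\eqref{eq:dyadic} is at most
\[
32|\mathcal Q|L^{3/2}I(f)+16\nu N(\nu^3+2\nu)e^{-L}.
\]
The second term is at most $\zeta$ when $C_0$ is large enough.
\end{proof}

\subsection{Removing the error (proof of Lemma~\ref{lem:exp})}
Let $\psi(x)=\min\{x,1-x\}$ and $\kappa=e^{-2\bar J}/8$. We claim that there is $c_*=\Omega_B(\log^{-5/2}N)$ such that every increasing event $\mathcal A$ satisfies
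\begin{equation}\label{eq:iso}
I(\one_{\mathcal A})\ge c_*\,\psi(x),\qquad x=\varphi(\mathcal A).
\end{equation}
If $\kappa\le x\le1-\kappa$, this follows from Lemma~\ref{lem:approx} with $\zeta=\kappa/2$, since $2x(1-x)\ge\kappa$. Fix a value $c_*\le\kappa/2$ that works in this case for all graphs with the given $B$ and $N$. For the other values of $x$ we use induction on $|E|$, the case $E=\varnothing$ being trivial.

Pick an edge $e$ and let $\pi=\varphi(e\in X)$. By~\eqref{eq:ce}, $\pi\le2J_e$ and $1-\pi\ge8\kappa$. Let $\varphi^0$ and $\varphi^1$ be the laws of the other edges given that $e$ is closed or open. They are random cluster models on the graphs with $e$ deleted or contracted. Since $r\in[1/2,1]$ in~\eqref{eq:ce}, we have $\varphi^1\le2\varphi^0$ pointwise. Let $\mathcal A_0\subseteq\mathcal A_1$ be the two sections of $\mathcal A$, and put $x_i=\varphi^i(\mathcal A_i)$. Then $x_0\le x\le x_1$ and $x=\pi x_1+(1-\pi)x_0$. By induction,
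\[
I(\one_{\mathcal A})\ge c_*\big(\pi\psi(x_1)+(1-\pi)\psi(x_0)\big)+J_e(1-\pi)\,\varphi^0(\mathcal A_1\setminus\mathcal A_0).
\]
If $x_0$ and $x_1$ lie on the same side of $1/2$, the first term equals $c_*\psi(x)$. This is so when $x>1-\kappa$, because then $1-x_0\le(1-x)/(1-\pi)<1/8$. The remaining case is $x<\kappa$ and $x_1>1/2$. Here $\varphi^0(\mathcal A_1)>1/4$ and $\varphi^0(\mathcal A_0)<1/8$, so the second term is at least $\pi\kappa/2\ge c_*\pi x_1$. Adding $c_*(1-\pi)x_0$ from the first term proves~\eqref{eq:iso}.

Finally, let $f$ be increasing with median $f_0$. Applying~\eqref{eq:iso} to its level sets gives
\[
I(f)=\int I(\one_{f>u})\,du\ge c_*\int\psi(\varphi(f>u))\,du=c_*\,\varphi[|f-f_0|]\ge\frac{c_*}2\,\varphi\big[|f-\varphi[f]|\big]. \tag*{\qed}
\]

\section{Concentration of the edge count}\label{sec:conc}

In this section we prove Lemma~\ref{lem:conc}. It rests on the following estimate. For $b=\gh$, the GHS inequality alone gives a bound of order $1/s$, and what matters is that the exponent below is smaller than one.

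\begin{lemma}\label{lem:energy}
Let $s\in(0,1]$, and suppose that $h_x\ge s\sum_{e\in E:\,e\ni x}J_e$ for all $x\in V$. Then for all distinct $a,b\in V^*$,
\[
\sum_{e\in E}J_e\av{\sigma_a\sigma_b;\sigma_e}\le3s^{-3/4}.
\]
\end{lemma}

The left side counts the edges at which two disjoint clusters touch. Two applications of the Cauchy--Schwarz inequality replace these clusters by a trail and an \emph{independent} cluster, and a trail enters a cluster for the first time only once. This is modelled on the treatment of non-intersection probabilities of random walks in~\cite{Law91}.

\subsection{Backbones}
We recall the backbone representation of~\cite{Aiz82}, in the form we need. Splitting an edge into parallel edges changes neither the model nor the sum in Lemma~\ref{lem:energy}. So we may assume that $J_e\le1$, and hence $J_e\le\frac43t_e$, for $e\in E$. For each $x\in V$ and each $e\in E$ at $x$, split off from the ghost edge of $x$ a parallel ghost edge $e^x$ with coupling $sJ_e$. The hypothesis of the lemma makes this possible. Order the edges at every vertex so that, at $x$, each $e^x$ immediately precedes $e$.

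Fix $a\in V$ and consider trails in $G^*$ that start at $a$. When a trail leaves $x$ through $e$, \emph{mark} all edges at $x$ up to and including $e$. The trail $\gamma$ is \emph{admissible} if each of its edges is unmarked when it is reached. Let $\bar\gamma$ be the final set of marked edges, let $y(\gamma)$ be the last vertex, and put
\[
\rho(\gamma)=t^\gamma\,Z(G^*-\bar\gamma)/Z(G^*).
\]
Given an edge set $\eta$ with $\partial\eta=\{a,b\}$, its \emph{greedy trail} starts at $a$ and always takes the first unmarked edge of $\eta$. By parity, it can only get stuck at $b$. An admissible $\gamma$ is a prefix of the greedy trail exactly when $\eta\cap\bar\gamma$ is the edge set of $\gamma$. By (C1), these sets $\eta$ have total weight $\rho(\gamma)\,\tau_{G^*-\bar\gamma}(y(\gamma),b)$. So if $\cT$ is a family of admissible trails, none a prefix of another, then
\begin{equation}\label{eq:prefix}
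\sum_{\gamma\in\cT}\rho(\gamma)\,\tau_{G^*-\bar\gamma}(y(\gamma),b)\le\tau_{G^*}(a,b)\le1\qquad\text{for every }b\ne a.
\end{equation}

Let $\Gamma$ be the set of nonempty admissible trails that use only edges of $E$. Then
\begin{equation}\label{eq:length}
\sum_{\gamma\in\Gamma}\rho(\gamma)\le1/s .
\end{equation}
To see this, suppose that the last step of $\gamma\in\Gamma$ leaves $x$ through $e$, and let $\gamma^*$ take $e^x$ instead. Any earlier step that marked $e^x$ would also have marked $e$, so $\gamma^*$ is admissible. It marks a subset of $\bar\gamma$, and $\tanh(sJ_e)\ge s\,t_e$, so $\rho(\gamma^*)\ge s\rho(\gamma)$. The trails $\gamma^*$ are distinct and end at their first visit to $\gh$. Now~\eqref{eq:length} follows from~\eqref{eq:prefix} with $b=\gh$.

\subsection{Proof of Lemma~\ref{lem:energy}}
By (C2), $\av{\sigma_a\sigma_b;\sigma_x\sigma_y}=\db{x\nlr y}^{ab\triangle xy,\varnothing}$. Every cluster contains an even number of sources. So on this event $K(a)\ne K(b)$, and each of these clusters contains one of $x,y$. At least one of them avoids $\gh$. By (C3), the sum in the lemma is at most $R(a,b)+R(b,a)$, where
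\[
R(a,b)=\sum_{e=(x,y)}J_e\,\db{\one(a\nlr\gh)\ \tau_{G^*\setminus K(a)}(b,y)}^{ax,\varnothing}
\]
and the sum is over both orientations of the edges of $E$. We bound $R(a,b)$, and we may assume $a\ne\gh$. By Cauchy--Schwarz, $R(a,b)^2\le R_1R_2$ with
\[
R_1=\sum_{e=(x,y)}J_e\,\db{a\nlr\gh}^{ax,\varnothing},\qquad
R_2=\sum_{e=(x,y)}J_e\,\db{\one(a\nlr\gh)\ \tau_{G^*\setminus K(a)}(b,y)^2}^{ax,\varnothing}.
\]
By (C2), $\db{a\nlr\gh}^{ax,\varnothing}=\av{\sigma_a;\sigma_x}$, so~\eqref{eq:ghs} gives $R_1\le1/s$. It suffices to prove
\begin{equation}\label{eq:R2}
R_2\le\tfrac43s^{-1/2},
\end{equation}
because then $R(a,b)+R(b,a)\le2\sqrt{4/3}\,s^{-3/4}\le3s^{-3/4}$.

By (C2) and (C3), the square in $R_2$ is the conditional probability, given $K(a)$, that $b$ and $y$ lie outside $K(a)$ and are connected. Conditioning on $K(b)$ instead, we obtain
\[
R_2=\sum_{A\not\ni a}\P(K(b)=A)\sum_{e=(x,y):\ x\notin A,\ y\in A}J_e\,\db{a\nlr\gh}^{ax,\varnothing}_{G^*\setminus A},
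\]
where the event $a\nlr\gh$ is automatic if $\gh\in A$.

Let $\cT(A)$ be the set of trails in $\Gamma$ whose last vertex is in $A$ and whose other vertices are not. In the inner term, let $\eta$ be the set of edges with an odd number of copies in $\bn_1$. Then $\eta\cup\{e\}$ has sources $\{a,y\}$, and $e$ is its only edge that meets $A$. Its greedy trail $\gamma$ ends with $e$ and avoids $\gh$, so $\gamma\in\cT(A)$. The edges of $\eta$ not on $\gamma$ form a sourceless subgraph of $(G^*\setminus A)-\bar\gamma$. Using (C1) and $J_e\le\frac43t_e$, we get
\begin{equation}\label{eq:Lambda}
R_2\le\frac43\sum_{\gamma\in\Gamma}\rho(\gamma)\sum_{A:\,\gamma\in\cT(A)}\P(K(b)=A)\,\Lambda(A,\gamma),
\end{equation}
where
\[
\Lambda(A,\gamma)=\frac{Z((G^*\setminus A)-\bar\gamma)}{Z(G^*\setminus A)}\cdot\frac{Z(G^*)}{Z(G^*-\bar\gamma)} .
\]

The point is that $\Lambda^2$ is bounded by a likelihood ratio. On any graph $\sG$, the sourceless currents have total weight $Z(\sG)\prod_e\cosh J_e$ when a current $\bn$ is weighted by $\prod_eJ_e^{\bn(e)}/\bn(e)!$. Therefore
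\[
\P_\sG(K(b)=A)=w(A)\,\frac{Z(\sG\setminus A)^2}{Z(\sG)^2}\prod_{e\in\partial_EA}\cosh^{-2}J_e ,
\]
where $w(A)$ depends only on $\sG[A]$, and $\partial_EA$ is the edge boundary of $A$ in $\sG$. If $\gamma\in\cT(A)$, every edge of $\bar\gamma$ has an endpoint outside $A$. So deleting $\bar\gamma$ leaves $w(A)$ unchanged, and can only increase the last product. Hence
\[
\P(K(b)=A)\,\Lambda(A,\gamma)^2\le\P_{G^*-\bar\gamma}(K(b)=A).
\]
Write $c(\gamma)=\tau_{G^*-\bar\gamma}(y(\gamma),b)$ and $\pi(\gamma)=\P(\gamma\in\cT(K(b)))$. Each $A$ with $\gamma\in\cT(A)$ contains $y(\gamma)$. The sum of the last display over these $A$ is thus at most $\P_{G^*-\bar\gamma}(y(\gamma)\lr b)=c(\gamma)^2$. By Cauchy--Schwarz, the inner sum in~\eqref{eq:Lambda} is at most $c(\gamma)\sqrt{\pi(\gamma)}$. Consequently,
\[
R_2\le\frac43\Big(\sum_{\gamma\in\Gamma}\rho(\gamma)c(\gamma)\Big)^{1/2}\Big(\sum_{\gamma\in\Gamma}\rho(\gamma)c(\gamma)\pi(\gamma)\Big)^{1/2}.
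\]
The first sum is at most $1/s$ by~\eqref{eq:length}. The second equals $\E\sum_{\gamma\in\cT(K(b))}\rho(\gamma)c(\gamma)$. No trail of $\cT(A)$ is a prefix of another, so this is at most $1$ by~\eqref{eq:prefix}. This proves~\eqref{eq:R2}. \qed

\subsection{Proof of Lemma~\ref{lem:conc}}
For $|\theta|\le1$ and $s\in[0,1]$, let $u(\theta,s)$ be the mean of $|X|$ under the distribution proportional to $e^{\theta|X|}\varphi_s(X)$, where $\varphi_s$ has fields $h_v+s\,d(v)$. This distribution is the random cluster model with couplings $J_e(\theta)=\frac12\log(1+e^\theta(e^{2J_e}-1))$. We have
\[
J_e'(\theta)=p_e(\theta)/2\le J_e(\theta)\le3J_e,\qquad p_e'(\theta)\le p_e(\theta).
\]
By the Edwards--Sokal coupling, $u=\sum_{e\in E}p_e(\theta)(1+\av{\sigma_e})/2$. For $s>0$, Lemma~\ref{lem:energy} applies with parameter $s/3$, and $3(s/3)^{-3/4}\le7s^{-3/4}$. Since $J(E)\le N/2$,
\begin{align*}
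0\le\partial_\theta u&\le\sum_{e\in E}p_e(\theta)+\sum_{e,e'\in E}J_e(\theta)J_{e'}(\theta)\av{\sigma_e;\sigma_{e'}}\le14Ns^{-3/4},\\
0\le\partial_su&\le\sum_{x\in V}d(x)\sum_{e\in E}J_e(\theta)\av{\sigma_x\sigma_\gh;\sigma_e}\le7Ns^{-3/4}.
\end{align*}
Integrate along the path $(0,0)\to(0,s)\to(\theta,s)\to(\theta,0)$. This gives the H\"older estimate
\[
|u(\theta,s')-u(0,0)|\le(28+14+28)\,Ns^{1/4}\qquad\text{for }|\theta|\le s,\ s'\in\{0,s\}.
\]
Now take $s=N^{-4/5}$. Since $u(\theta,s')$ is the derivative in $\theta$ of $\log\varphi_{s'}[e^{\theta|X|}]$,
\[
\log\varphi_{s'}\big[e^{\pm s(|X|-u(0,0))}\big]\le70Ns^{5/4}=70 .
\]
Markov's inequality completes the proof. \qed

\appendix

\section{Proof of Theorem~\ref{thm:main}}\label{app}

Let $L=\log(n/\eps)$. The input graph is simple, so $\log m=O(L)$. If there are no edges, now or after the contraction below, the spins are independent and we sample them directly.

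\subsection{Contraction}
The idea of contracting pairs that almost surely agree is from~\cite{FGZ26}. To handle arbitrary activities, we find these pairs by sampling, in the spirit of~\cite{KKT95}.

Let $r=\lceil8\log(8m/\eps)\rceil$. For $e\in E$, let $q_e$ be the probability that the endpoints of $e$ are connected in a $\mathrm{Poisson}(J/r)$ multigraph on $G$. A multigraph has fewer than $n$ bridges, so Mecke's formula gives
\begin{equation}\label{eq:kkt}
\sum_{e\in E}\frac{J_e}{r}(1-q_e)\le n .
\end{equation}
Draw $r$ independent such multigraphs, recording only which edges are present. Select the edges whose endpoints are connected in at least half of them. This takes time $O((m+n)r)$. By Hoeffding's inequality, except with probability $2me^{-r/8}\le\eps/4$, every selected edge has $q_e\ge1/4$ and every other edge has $q_e\le3/4$. Assume this from now on. By~\eqref{eq:kkt}, the unselected edges have total coupling at most $4rn$. The algorithm checks this bound and aborts if it fails.

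By (C4), $\bw$ contains $\xi$, which is a sum of $r$ independent $\mathrm{Poisson}(J/r)$ multigraphs. So the endpoints of a selected edge have different spins with probability at most $(3/4)^r$. Conditioning $\mu$ on agreement along all selected edges therefore changes it by at most $m(3/4)^r\le\eps/8$ in total variation.

The conditioned measure is the Ising model on the graph with the selected edges contracted and loops removed. The fields of merged vertices are multiplied, so they remain at most $1-\delta$. Split each remaining edge into $\lceil J_e\rceil$ equal parallel edges. The resulting instance has $B=e^2$, $N=O(nL)$, and $m'\le m+4rn$ edges.

\subsection{Simulation}
On this instance, run the Glauber dynamics from the all-open state in continuous time, with a rate-one clock on each edge, up to a time
\[
T=O\big(\min\{\delta^{-1}L,\ N^{4/5}L^{9/2}\}\big).
\]
This amounts to a $\mathrm{Poisson}(m'T)$ number of steps, and the distance to stationarity never increases with the number of steps. By Theorem~\ref{thm:mix} and a Poisson tail bound, a large enough constant in $T$ puts the result within $\eps/4$ of $\varphi$.

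Each ring of a clock comes with a uniform $U\in[0,1]$, and leaves the edge $e$ open exactly when $U\le c_e(X)$. Rings with $U\le p_e$ occur at total rate $\sum_ep_e\le N$, and we generate all of them. There are $O(NT)$ of these except with probability $\eps/4$, in which case we abort. A ring with $U>p_e$ closes $e$ regardless of $X$, so we generate such rings only for open edges, using a priority queue of exponential timers. Each of them closes an edge, so there are $O(m'+NT)$ of them.

To evaluate~\eqref{eq:ce}, we maintain the components of $X$ with the dynamic connectivity structure of~\cite{HLT01}, and store products of the $\lambda_v$ in its Euler tour trees. Each event then costs $O(L^2)$ amortized time.

Finally, we apply the Edwards--Sokal coupling and undo the contraction. The total error is at most $\eps/4+\eps/8+\eps/4+\eps/4<\eps$, and the total time is
\[
O\big((m'+NT)L^2\big)=O\Big(\big(m+n\min\{\delta^{-1},n^{4/5}\}\big)L^9\Big). \tag*{\qed}
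\]

\end{document}
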